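\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\aut}[1]{{\mathcal #1}}
\newcommand{\mot}[1]{{\mathbf #1}}
\newcommand{\pres}[1]{\langle #1\rangle}
\newcommand{\md}{{\mathfrak m\mathfrak d}}
\newcommand{\normal}{\trianglelefteq}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Finiteness is decidable for the groups of all\\
invertible-reversible Mealy automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the group generated by an invertible-reversible Mealy automaton
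is either infinite or of order at most a computable function of the numbers of
states and letters. Finiteness is therefore decidable for these groups, on any
alphabet and any stateset. So is irreducibility for lattices acting freely and
transitively on the vertices of a product of two trees. We also give a
counterexample to the criterion previously proposed for two letters.
\end{abstract}

\section{Introduction}
\emph{Automaton groups} are described by a finite table and have a solvable
word problem, yet no algorithm is known to tell whether such a group is
finite. The question goes back to Grigorchuk, Nekrashevych, and
Sushchanskii~\cite[Problem~7.2.1(b)]{gns}. Two neighbouring problems are
undecidable: finiteness of automaton semigroups~\cite{gil14}, and finiteness of
the order of an element of an automaton group~\cite{gil18,bm}. On the positive
side, finiteness is decidable for bounded automata~\cite{bw,bar}.

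Invertible-reversible automata lie far from bounded ones. Those which are not
bireversible generate infinite groups~\cite{aklmp}, and the bireversible case
was left open there. Later work has dealt with torsion~\cite{gk} and with free
subsemigroups~\cite{fm}. The closest result to ours is due to
Klimann~\cite{kli}, who proved that the semigroup of a reversible two-state
automaton is finite or free, and gave a decision procedure for the finiteness
of invertible-reversible automata having two states or two letters.

In this paper we remove the restriction on the size: finiteness is decidable
for every invertible-reversible automaton. This follows from a computable bound
on the order of the group when it is finite. A specific bound, for all
invertible automata, is conjectured in~\cite{kmp}. Our argument also repairs
the two-letter case. Indeed, the procedure of~\cite{kli} rests on the claim that
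finiteness is equivalent to \(\md\)-triviality, and we show by a seven-state
example that this claim is false. The dichotomy between finite and free
semigroups is not affected.

Bireversible automata are closely tied to lattices in products of two
trees~\cite{gm,bk}, and an infinite group corresponds to an irreducible lattice.
Caprace points out in~\cite[Section~4]{cap} that no algorithmic criterion is
known for the irreducibility of a BMW-group, that is, of a lattice acting freely
and transitively on the vertices. Our theorem provides one.

Related bounds in group theory concern finite \(p\)-groups with two isomorphic
maximal subgroups~\cite{sims,gla}, self-similar finite \(p\)-groups of given
rank~\cite{bffv}, and vertex-transitive graphs whose group has a given
exponent~\cite{bs}. Like the last of these works, we use the solution of the
restricted Burnside problem; here the exponent is not given and has to be
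bounded. We also use the classification of finite simple groups. The resulting
bound is far too large for computations. We do not settle the finiteness
problem for non-reversible automata, even on two letters.

Section~\ref{sec-def} fixes the notation. Section~\ref{sec-tools} embeds a
finite automaton group in a factorized finite group and collects the tools
needed to study the latter. The bound is proved in Section~\ref{sec-main}.
Section~\ref{sec-dec} contains the decidability results and the counterexample.
The main idea is that, along a chief series of the factorized group, only a
bounded number of factors act on the letters or on the states, and each of them
has a bounded cost.

\section{Groups generated by Mealy automata}\label{sec-def}
\subsection{Mealy automata}
A \emph{Mealy automaton} \(\aut A=(A,\Sigma,\delta,\rho)\) consists of a finite
\emph{stateset} \(A\), a finite \emph{alphabet} \(\Sigma\), both non-empty, and
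maps \(\delta_i:A\to A\) for \(i\in\Sigma\) and \(\rho_x:\Sigma\to\Sigma\) for
\(x\in A\). It is \emph{invertible} when every \(\rho_x\) is bijective, and
\emph{reversible} when every \(\delta_i\) is bijective. Exchanging the roles of
\((A,\delta)\) and \((\Sigma,\rho)\) gives the \emph{dual} automaton.

\subsection{Automaton groups}
The maps \(\rho_x\) and \(\delta_i\) extend to length-preserving maps on words by
\[
\rho_x(i\mot s)=\rho_x(i)\,\rho_{\delta_i(x)}(\mot s),\qquad
\delta_i(x\mot u)=\delta_i(x)\,\delta_{\rho_x(i)}(\mot u).
\]
For \(\mot u=x_1\cdots x_k\), put \(\rho_{\mot u}=\rho_{x_k}\circ\dots\circ\rho_{x_1}\).
If \(\aut A\) is reversible, each \(\delta_i\) permutes each \(A^k\). If
\(\aut A\) is invertible, the \(\rho_x\) are permutations of \(\Sigma^*\) and
generate a group \(\pres{\aut A}\). This group is finite if and only if the
semigroup of all \(\rho_{\mot u}\) is finite, and then the two coincide. Whether
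\(\rho_{\mot u}=\rho_{\mot v}\) can be decided by the classical minimization of
automata.

The \emph{section} \(g_{|\mot s}\) of \(g\in\pres{\aut A}\) at
\(\mot s\in\Sigma^*\) is defined by
\(g(\mot s\mot s')=g(\mot s)g_{|\mot s}(\mot s')\). Writing \(gh\) for
\(g\circ h\), we have
\begin{equation}\label{eq-sec}
(gh)_{|\mot s}=g_{|h(\mot s)}\,h_{|\mot s},\qquad
g_{|\mot s\mot s'}=(g_{|\mot s})_{|\mot s'},\qquad
(\rho_{\mot u})_{|i}=\rho_{\delta_i(\mot u)}.
\end{equation}

In any group, we write \(g^h=h^{-1}gh\). The subgroup generated by the \(e\)-th
powers in a group \(H\) is denoted by \(H^{[e]}\), and \(|H|_r\) is the largest
power of the prime \(r\) dividing \(|H|\). We freely use the fact that a subgroup
of index \(b\) in an \(n\)-generated group is \(nb\)-generated.

\section{Basic tools}\label{sec-tools}
We first combine a finite automaton group and its dual into one finite group
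(\S~\ref{sec-fact}), by the classical Zappa--Sz\'ep construction. This is a
finite counterpart of the square-complex group of~\cite{gm}. We then state what
is needed from the theory of finite groups (\S~\ref{sec-finite}), and prove two
lemmas on abelian normal subgroups (\S~\ref{sec-ab}).

\subsection{The factorized group of an automaton}\label{sec-fact}
An \emph{\(n\)-factorization} is a finite group \(\Omega\) with two subgroups
\(G\) and \(D\) such that \(\Omega=GD\) and such that the following holds, both as
stated and with \(G\) and \(D\) exchanged. There are a subset \(T\subseteq D\) and
a normal subgroup \(K\normal G\) such that:
\begin{itemize}
\item[(F1)] \(T\) generates \(D\), \(|T|\leq n\), and \(GT\subseteq TG\);
\item[(F2)] \([G:K]\) divides \(n!\), and \(K^t\leq G\) for all \(t\in T\);
\item[(F3)] no non-trivial subgroup of \(K\) is normalized by \(T\).
\end{itemize}
In particular \(G\) and \(D\) are \(n\)-generated, and \(\Omega\) is generated by
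\(G\) and \(T\).

\begin{proposition}\label{prop-fact}
Let \(\aut A\) be invertible-reversible, with at most \(n\) states and at most
\(n\) letters. If \(G=\pres{\aut A}\) is finite, there is an \(n\)-factorization
\(\Omega=GD\).
\end{proposition}

\begin{proof}
Every element of \(G\) is some \(\rho_{\mot u}\). By reversibility
and~\eqref{eq-sec}, each map \(g\mapsto g_{|i}\) from \(G\) to \(G\) is onto, hence
bijective. Write \(\mot s\sim\mot s'\) when \(g_{|\mot s}=g_{|\mot s'}\) for all
\(g\in G\). Then \(D=\Sigma^*/{\sim}\) is a finite group. If \(\mot s\sim\mot s'\),
then \(h(\mot s)\sim h(\mot s')\) for all \(h\in G\), because
\(g_{|h(\mot s)}=(gh)_{|\mot s}(h_{|\mot s})^{-1}\). So \(g(d)\in D\) and
\(g_{|d}\in G\) make sense for \(d\in D\). By~\eqref{eq-sec} and the definition
of sections, the product
\[
(d,g)(d',g')=\bigl(d\,g(d'),\ g_{|d'}\,g'\bigr)
\]
makes \(\Omega=D\times G\) a monoid. It contains \(D\) and \(G\) as subgroups, and
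each of its elements is uniquely of the form \(dg\). Hence \(\Omega\) is a group, in
which
\begin{equation}\label{eq-zs}
g\cdot d=g(d)\cdot g_{|d}\qquad(g\in G,\ d\in D).
\end{equation}

Let \(T\) be the image of \(\Sigma\) in \(D\), and \(K\) the subgroup of \(G\) fixing
every letter. Then (F1) and (F2) follow from~\eqref{eq-zs}, which gives
\(g^i=g_{|i}\) for \(g\in K\). If \(E\leq K\) is normalized by \(T\), its elements
fix all letters and have their sections in \(E\). So they fix all words,
and (F3) holds.

For the other side, let \(Q=\{\rho_x\mid x\in A\}\). The group \(D\) acts on \(Q\)
by taking sections; let \(K'\) be the kernel and \(T'=Q^{-1}\).
By~\eqref{eq-zs}, \(QD\subseteq DQ\), so \(DT'\subseteq T'D\). Also
\(qdq^{-1}=q(d)\in D\) for \(q\in Q\) and \(d\in K'\). Finally, let \(E\leq K'\) be
normalized by \(T'\), hence by \(G\), and let \(d\in E\). Comparing
\(gd=(gdg^{-1})g\) with~\eqref{eq-zs} gives \(g_{|d}=g\) for all \(g\in G\), so
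\(d=1\).
\end{proof}

Two consequences of the definition will be used.

\begin{remark}\label{rem-primes}
In an \(n\)-factorization, every prime divisor of \(|\Omega|\) is at most \(n\).
\end{remark}
Indeed, for a prime \(p>n\), the elements of order \(p\) in \(G\) lie in \(K\) and
are permuted by \(T\), by (F2). By (F3) there are none. The same holds in \(D\),
and \(|\Omega|\) divides \(|G||D|\).

\begin{remark}\label{rem-closure}
Let \(E\leq G\), and let \(E^G\) be its normal closure in \(G\). If \(E^t\leq E^G\)
for all \(t\in T\), then \(E^G\normal\Omega\). The same holds for the images of
\(G\) and \(T\) in any quotient of \(\Omega\).
\end{remark}
Indeed, writing \(gt=t'g'\) as in (F1), we get \((E^g)^t=(E^{t'})^{g'}\leq E^G\).

\subsection{Simple groups and groups of given exponent}\label{sec-finite}
The next lemma is a standard consequence of the classification. We refer
to~\cite{atlas} for the orders of the simple groups and of their outer
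automorphism groups, and to~\cite[\S~4.10]{gls} for their Sylow subgroups.

\begin{lemma}\label{lem-simple}
Let \(S\) be a non-abelian finite simple group.
\begin{itemize}
\item[(a)] For some odd prime \(r\) not dividing \(|\Out(S)|\), the Sylow
\(r\)-subgroups of \(S\) are cyclic and non-trivial.
\item[(b)] \(|S|\) is at most a computable function of its largest prime divisor.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that \(S\) is alternating, sporadic, the Tits group,
\(\mathrm{PSL}_2(p)\) with \(p\) prime, or one of
\[
\mathrm{PSL}_2(8),\quad \mathrm{PSL}_3(4),\quad \mathrm{PSL}_6(2),\quad
\mathrm{PSU}_4(2),\quad \mathrm{Sp}_6(2),\quad \mathrm{P}\Omega_8^+(2).
\]
The largest prime divisor \(r\) of \(|S|\) is at least~5 and divides \(|S|\) exactly
once, while \(\Out(S)\) is a \(\{2,3\}\)-group. The alternating group has degree
less than \(2r\), and \(r=p\) for \(\mathrm{PSL}_2(p)\). Both claims follow.

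Otherwise \(S\) is of Lie type over a field of order \(q=p^f\). Let \(e\) be the
largest integer such that the cyclotomic factor \(\Phi_e(q)\) occurs in the order
formula of \(S\). It occurs once, and \(e\) is at least the rank. The cases already
treated cover the exceptions to Zsigmondy's theorem~\cite{zsi}, so there is a
prime \(r\) modulo which \(p\) has order \(fe\geq3\). Then \(r>fe\) and \(r\geq5\), and
the Sylow \(r\)-subgroups of \(S\) are non-trivial and lie in cyclic tori. A prime
divisor of \(|\Out(S)|\) divides \(6f\), or else \(e>2\) and it divides \(q^2-1\). So
it is not \(r\), which proves~(a). Since \(p\) and \(r\) divide \(|S|\) and \(fe<r\),
we get~(b).
\end{proof}

\begin{theorem}[Restricted Burnside problem~\cite{hh,zel}]\label{thm-rbp}
There is a computable function \(\beta\) such that every finite \(d\)-generated
group of exponent dividing \(e\) has order at most \(\beta(d,e)\).
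\end{theorem}

The existence of a bound is Zelmanov's theorem, together with the Hall--Higman
reduction and the classification. Here is one way to compute it. By
Lemma~\ref{lem-simple}(b), the composition factors of such a group \(H\) have order
at most a computable number \(c\). Suppose \(|H|>b\), and let \(N\) be minimal among
the normal subgroups of index at most \(b\). Then \(N\neq1\) has a proper subgroup of
index at most \(c\), whose core in \(H\) has index in the interval \((b,(bc)!\,]\).
So it suffices to search for a \(b\) such that no \(d\)-generated group of exponent
dividing \(e\) has its order in this interval. The search ends because a bound
exists.

\subsection{Partial automorphisms and abelian normal subgroups}\label{sec-ab}
\textbf{In this subsection \(T\) is any index set, \(m\geq1\) is an integer, and
\(\varepsilon(m)=(m!)^m\).}

\begin{lemma}\label{lem-module}
Let \(Y\) be a finite group, \(V\) a finite right \(\Z Y\)-module, and \(V^\circ\) a
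submodule of index at most \(m\). For \(t\in T\), let \(\alpha_t\in\Aut(Y)\), and let
\(f_t:V^\circ\to V\) be an additive map such that
\(f_t(vy)=f_t(v)\alpha_t(y)\). Assume that no non-zero submodule of \(V^\circ\) is
mapped into itself by every \(f_t\). Then \(\varepsilon(m)V=0\), and
\(y^{\varepsilon(m)}\) acts trivially on \(V\) for all \(y\in Y\).
\end{lemma}

\begin{proof}
Let \(I\) be the two-sided ideal of \(\Z Y\) generated by \(m!\) and all the
\(y^{m!}-1\). We have \(VI\subseteq V^\circ\) and \(\alpha_t(I)=I\). In particular
\(f_t(V'I^j)=f_t(V')I^j\) for every submodule \(V'\) of \(V^\circ\).

Choose \(j\geq1\) with \(VI^j=VI^{j+1}\), and call this submodule \(V'\). Then
\(V'=V'I^j\subseteq V^\circ\) and \(f_t(V')=f_t(V')I^j\subseteq V'\). Hence \(V'=0\),
and \(I\) acts nilpotently on \(V\).

Now let \(V_j=\{v\in V\mid vI^j=0\}\), so that \(f_t(V_j\cap V^\circ)\subseteq V_j\).
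The submodules \(V_j+V^\circ\) increase with \(j\) and have index at most \(m\). So
\(V_j+V^\circ=V_{j+1}+V^\circ\) for some \(j<m\), which gives
\(V_{j+1}=V_j+(V_{j+1}\cap V^\circ)\). Therefore
\[
V_{j+1}I^j=(V_{j+1}\cap V^\circ)I^j .
\]
This submodule lies in \(V^\circ\) and is mapped into itself by every \(f_t\), so it
is zero. Thus \(V_{j+1}=V_j\), and by nilpotency \(V_j=V\). So \(VI^m=0\).

Clearly \(\varepsilon(m)\in I^m\). If \(z\in Y\) and \(z-1\in I^j\) with \(j\geq1\),
then \(z^{m!}-1\in I^{j+1}\) by the binomial formula. Hence
\(y^{\varepsilon(m)}-1\in I^m\).
\end{proof}

\begin{lemma}\label{lem-neutral}
Let \(Y\) be a finite group, \(W\) an abelian normal subgroup, and \(Y^\circ\) a normal
subgroup of index at most \(m\) such that \(Y=WY^\circ\). For \(t\in T\), let
\(\alpha_t\in\Aut(Y/W)\), and let \(\varphi_t:Y^\circ\to Y\) be an injective
homomorphism such that \(\varphi_t(y)W=\alpha_t(yW)\). Then there is \(Z\normal Y\),
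contained in \(Y^\circ\) and satisfying \(\varphi_t(Z)=Z\) for all \(t\), such that the
exponent of \(Y/Z\) divides \(\varepsilon(m)^2\).
\end{lemma}

\begin{proof}
Let \(Z\) be the largest normal subgroup of \(Y\) which lies in \(Y^\circ\) and is
invariant under every \(\varphi_t\). The hypotheses pass to \(Y/Z\), so we may assume
\(Z=1\). Put \(e=\varepsilon(m)\).

The group \(Y/W\) acts on \(W\) by conjugation, and each of its elements has a
representative in \(Y^\circ\). So Lemma~\ref{lem-module} applies to \(V=W\),
\(V^\circ=W\cap Y^\circ\) and the restrictions of the \(\varphi_t\). Its last
hypothesis holds because \(Z=1\). We obtain that \(W^{[e]}=1\) and that \(W\) is central
in \(L=WY^{[e]}\).

Since \(L=W(L\cap Y^\circ)\), it follows that \(L^{[e]}=(L\cap Y^\circ)^{[e]}\).
Since \(L/W\) is characteristic in \(Y/W\), we have \(\varphi_t(L\cap Y^\circ)\leq L\).
Hence the normal subgroup \(L^{[e]}\) lies in \(Y^\circ\) and is invariant under
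every \(\varphi_t\). So \(L^{[e]}=1\), and the exponent of \(Y\) divides \(e^2\).
\end{proof}

\section{The group is either infinite or of bounded order}\label{sec-main}

\begin{theorem}\label{th-main}
There is a computable function \(f\) with the following property. If \(\aut A\) is an
invertible-reversible Mealy automaton with at most \(n\) states and at most \(n\)
letters, then \(\pres{\aut A}\) is infinite or has order at most \(f(n)\).
\end{theorem}

Only finitely many automata are concerned for a given \(n\), so the whole content of
the theorem is that \(f\) is computable. The theorem follows from
Proposition~\ref{prop-fact} and Proposition~\ref{prop-bound} below.

\medskip
\textbf{For the rest of this section, \(\Omega=GD\) is an \(n\)-factorization, and
\(T\) and \(K\) satisfy (F1)--(F3) for \(G\).}

Let \(\Lambda\normal\Omega\). Call a subgroup \(C\) of \(G\)
\emph{\(\Lambda\)-stable} if
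\[
G\cap\Lambda\leq C\leq(G\cap\Lambda)K\qquad\text{and}\qquad C\Lambda\normal\Omega .
\]
Then \(C=G\cap C\Lambda\), and therefore
\begin{equation}\label{eq-stable}
C\normal G,\qquad C=(G\cap\Lambda)(C\cap K),\qquad (C\cap K)^t\leq C\quad(t\in T).
\end{equation}
The \(\Lambda\)-stable subgroups of \(D\) are defined symmetrically. The group \(G\)
is \(\Omega\)-stable, while by (F3) the only \(1\)-stable subgroup of \(G\) is trivial.
So we move \(\Lambda\) down from \(\Omega\) to \(1\), keeping track of the index of a
stable subgroup.

\begin{lemma}\label{lem-stable}
Let \(\Lambda'\leq\Lambda\) be normal subgroups of \(\Omega\), and let bars denote
images in \(\Omega/\Lambda'\).
\begin{itemize}
\item[(a)] If \((G\cap\Lambda')K=(G\cap\Lambda)K\), every \(\Lambda\)-stable subgroup
of \(G\) is \(\Lambda'\)-stable.
\item[(b)] If \(Z\leq\bar K\) is normalized by \(\bar T\), then \(G\) has a
\(\Lambda'\)-stable subgroup of index at most \([\bar G:Z]\).
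\end{itemize}
\end{lemma}

\begin{proof}
(a) Let \(C\) be \(\Lambda\)-stable. Then \(G\cap\Lambda'\leq C\leq(G\cap\Lambda')K\),
so \(C\Lambda'=(C\cap K)\Lambda'\). By~\eqref{eq-stable}, this group is normalized
by \(G\) and by \(T\).

(b) The normal closure of \(Z\) in \(\bar G\) lies in \(\bar K\), and is normal in
\(\bar\Omega\) by Remark~\ref{rem-closure}. Take its preimage in \(G\).
\end{proof}

\textbf{In the next two subsections, \(M=\Lambda/\Lambda'\) is a chief factor of
\(\Omega\), both \(G\) and \(D\) have a \(\Lambda\)-stable subgroup of index at most
\(b\), and \(C\) is such a subgroup of \(G\). A quantity is \emph{bounded} if it is
at most a computable function of \(n\) and \(b\).} Note that \(C\) is
\(nb\)-generated. Bars denote images in \(\Omega/\Lambda'\).

\subsection{Abelian chief factors}

\begin{proposition}\label{prop-ab}
If \(M\) is abelian, then \(G\) has a \(\Lambda'\)-stable subgroup of bounded index.
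\end{proposition}

\begin{proof}
Let \(Y=\bar C\), \(W=\bar G\cap M=\overline{G\cap\Lambda}\) and
\(Y^\circ=\overline{C\cap K}\). By~\eqref{eq-stable}, \(Y=WY^\circ\), and conjugation
by \(t\in T\) maps \(Y^\circ\) into \(Y\). It also induces an automorphism of
\(Y/W\cong\bar CM/M\), since \(\bar CM\normal\bar\Omega\). Lemma~\ref{lem-neutral}
gives a subgroup \(Z\leq\bar K\), normal in \(\bar C\) and normalized by \(\bar T\),
such that \(\bar C/Z\) has bounded exponent. By Theorem~\ref{thm-rbp},
\(\bar C/Z\) has bounded order. We conclude by Lemma~\ref{lem-stable}(b).
\end{proof}

\subsection{Non-abelian chief factors}
Here \(M=S_1\times\dots\times S_k\), where each \(S_j\) is isomorphic to a non-abelian
simple group \(S\). By Remark~\ref{rem-primes} and Lemma~\ref{lem-simple}(b), \(|S|\)
is bounded. Our aim is to bound \(k\). The idea is that one of \(G\) and \(D\) meets a
Sylow subgroup of \(M\) in a large subgroup, and that this forces it to have short
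orbits on the simple factors.

Let \(\pi:\Omega\to\Aut(M)\) be the action by conjugation, and let hats denote images
under \(\pi\). We identify \(M\) with \(\pi(\Lambda)\), a minimal normal subgroup of
\(\hat\Omega\), and we also write \(t\) for \(\pi(t)\). The group \(\hat\Omega\) acts
transitively on the set \(\Delta=\{1,\dots,k\}\) indexing the factors. Fix a prime
\(r\) as in Lemma~\ref{lem-simple}(a).

\begin{lemma}\label{lem-count}
One of \(|\hat G\cap M|_r\) and \(|\hat D\cap M|_r\) is at least \(r^{k/4}\).
\end{lemma}

\begin{proof}
The group \(\hat\Omega/M\) embeds in \(\Out(S)\wr\Sym(k)\). As \(r\) is odd and does
not divide \(|\Out(S)|\), we get \(|\hat\Omega/M|_r\leq r^{k/2}\). Since
\(|\hat\Omega|\) divides \(|\hat G||\hat D|\),
\[
|M|_r\,|\hat\Omega/M|_r\leq|\hat G\cap M|_r\,|\hat D\cap M|_r\,|\hat\Omega/M|_r^2 .
\]
The result follows from \(|M|_r\geq r^k\).
\end{proof}

In order to bound \(k\) we may exchange \(G\) and \(D\). \textbf{For the next three
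lemmas, we assume that \(N=\hat G\cap M\) satisfies \(|N|_r\geq r^{k/4}\).} Let \(V\) be
a Sylow \(r\)-subgroup of \(N\), and put \(P=\hat CN\). Then
\(PM=\pi(C\Lambda)\normal\hat\Omega\) and \(P=\hat G\cap PM\). It follows that:
\begin{itemize}
\item \(P\) is normal of index at most \(b\) in \(\hat G\), and
\((P\cap\hat K)^t\leq P\) for \(t\in T\);
\item conjugation by \(t\in T\) induces an automorphism \(\alpha_t\) of the
\(nb\)-generated group \(U=P/N\cong PM/M\);
\item the orbits of \(P\) on \(\Delta\) are those of \(PM\), so they all have the same
size, say \(\ell\).
\end{itemize}

The first lemma is an argument in the style of Wielandt~\cite{wie}.

\begin{lemma}\label{lem-covered}
If \(N=M\), then \(\ell\) is bounded.
\end{lemma}

\begin{proof}
Let \(H\leq\Omega\) with \(M\leq\pi(H)\). If two normal subgroups of \(H\) have image
\(M\), so has their intersection, because it contains their commutator and \(M\) is
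perfect. So there is a smallest normal subgroup \(E(H)\) of \(H\) with image \(M\). It
satisfies \(E(H^\omega)=E(H)^\omega\) for \(\omega\in\Omega\).

Let \(L\) be the intersection of \(K\) and of the cores in \(G\) of the \(K^t\),
\(t\in T\). It is normal of bounded index in \(G\). Suppose that \(M\leq\pi(L)\), and let
\(L\leq H\leq G\). The group \(E(L)\) is normalized by \(G\), so \(E(H)\leq E(L)\). Then
\(E(H)\) is a normal subgroup of \(L\), so \(E(H)=E(L)\). In particular
\[
E(K)=E(L)=E(K^t)=E(K)^t\qquad(t\in T),
\]
which contradicts (F3).

Hence \(M\cap\pi(L)\) is a proper subgroup of \(M\), of bounded index, and normal in
\(\hat G\geq M\). It is the product of some of the \(S_j\). The other factors form a
non-empty \(\hat G\)-invariant set of bounded size, which contains an orbit of \(P\).
\end{proof}

\begin{lemma}\label{lem-automizer}
If \(N\neq M\), there is a bounded integer \(e\geq1\) such that \(c^e\) centralizes \(V\)
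for every \(c\) in the normalizer \(N_P(V)\).
\end{lemma}

\begin{proof}
Put
\[
Y=N_P(V)/C_N(V),\qquad W=N_N(V)/C_N(V).
\]
The group \(Y\) acts on \(V\), and its normal subgroup \(W\) acts faithfully. By the
Frattini argument, \(P=N\,N_P(V)\), so \(Y/W\) is identified with \(U\). The projection
\(V_j\) of \(V\) on \(S_j\) is cyclic by the choice of \(r\). Hence \(V\) is abelian, and so
is \(W\), which embeds in \(\prod_j\Aut(V_j)\). As \(V\leq C_N(V)\), the order of \(W\) is
prime to \(r\).

Let \(m=n!\) and \(V^\circ=V\cap\hat K\). This subgroup is \(Y\)-invariant and has index at
most \(m\) in \(V\). For \(t\in T\), the group \((V^\circ)^t\) is an \(r\)-subgroup of \(N\).
Choose \(g_t\in N\) with \((V^\circ)^{tg_t}\leq V\), and define \(f_t:V^\circ\to V\) by
\(f_t(v)=v^{tg_t}\). Its image \(V^\circ_t\) has index at most \(m\) in \(V\).

\smallskip
\emph{First step: partial automorphisms of \(Y\).} Consider the subgroup
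\[
R_t=\bigl\{(y,y')\in Y\times Y\bigm| y'W=\alpha_t(yW)
\text{ and } f_t(v^y)=f_t(v)^{y'}\text{ for all }v\in V^\circ\bigr\}.
\]
Let \(c\in N_P(V)\cap\hat K\). The element \(c'=c^{tg_t}\) lies in \(P\) and normalizes
\(V^\circ_t\). So it normalizes \(C_N(V^\circ_t)\), of which \(V\) is a Sylow
\(r\)-subgroup. Hence \(c'z\in N_P(V)\) for some \(z\in C_N(V^\circ_t)\), and the image of
\((c,c'z)\) in \(Y\times Y\) belongs to \(R_t\). Thus the first projection of \(R_t\) has
index at most \(m\) in \(Y\).

The group \(R_t\) acts on \(V/V^\circ\) through the first coordinate, and on
\(V/V^\circ_t\) through the second. Let \(R^\circ_t\) be the subgroup acting trivially on
both; its index in \(R_t\) is at most \((m!)^2\). If \((y,1)\in R^\circ_t\), then \(y\) lies in
\(W\) and acts trivially on \(V^\circ\) and on \(V/V^\circ\). Its order being prime to \(r\),
it acts trivially on \(V\), so \(y=1\). In the same way, \((1,y')\in R^\circ_t\) implies
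\(y'=1\). So \(R^\circ_t\) is the graph of an injective homomorphism
\(\varphi_t:Y_t\to Y\), where \(Y_t\) has bounded index in \(Y\), and
\begin{equation}\label{eq-phi}
\varphi_t(y)W=\alpha_t(yW),\qquad f_t(v^y)=f_t(v)^{\varphi_t(y)}
\qquad(y\in Y_t,\ v\in V^\circ).
\end{equation}

\smallskip
\emph{Second step: an invariant subgroup of \(Y\).} Let \(Y^\circ\) be the intersection of
the cores in \(Y\) of the \(Y_t\). Its index \(h\) is bounded. Put \(Y_1=WY^{[h]}\). Since
\(Y^{[h]}\leq Y^\circ\), we have \(Y_1=W(Y_1\cap Y^\circ)\). Since \(Y_1/W=U^{[h]}\) is
invariant under \(\alpha_t\), we have \(\varphi_t(Y_1\cap Y^\circ)\leq Y_1\). By
Lemma~\ref{lem-neutral}, there is \(Z\normal Y_1\) on which every \(\varphi_t\) is
defined and restricts to an automorphism, and such that \(Y_1/Z\) has bounded exponent.

\smallskip
\emph{Third step: the action on \(V\).} Let \(V'\leq V^\circ\) be a subgroup mapped into
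itself by every \(f_t\). Then \((V')^t\leq(V')^{g_t^{-1}}\), so by
Remark~\ref{rem-closure} the normal closure of \(V'\) in \(\hat G\) is normal in
\(\hat\Omega\). It lies in the proper subgroup \(N\) of the minimal normal subgroup
\(M\), so \(V'=1\). In view of~\eqref{eq-phi}, Lemma~\ref{lem-module} applies to the
action of \(Z\) on \(V\), and shows that \(Z\) induces a group of bounded exponent. As
\(Y/Y_1\) and \(Y_1/Z\) have bounded exponent, the lemma follows.
\end{proof}

\begin{lemma}\label{lem-orbits}
In all cases, \(\ell\) is bounded.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-covered} we may assume \(N\neq M\). Let \(e\) be given by
Lemma~\ref{lem-automizer}, and let \(P_0=C_P(V)\). As \(P=N\,N_P(V)\), the image of \(P_0\)
in \(U\) contains \(U^{[e]}\). So \([P:P_0N]\leq b'\), where \(b'=\beta(nb,e)\). Since \(N\)
acts trivially on \(\Delta\), the group \(P_0\) has at most \(b'k/\ell\) orbits on \(\Delta\).

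For \(v\in V\), the set of indices at which \(v\) has a trivial component is
\(P_0\)-invariant. So, choosing one factor in each orbit of \(P_0\), the projection on
the chosen factors is injective on \(V\). Therefore
\[
r^{k/4}\leq|V|\leq|S|^{b'k/\ell},
\]
and \(\ell\leq4b'\log_2|S|\).
\end{proof}

\begin{proposition}\label{prop-nonab}
If \(M\) is non-abelian, then \(|M|\) is bounded, and \(G\) has a \(\Lambda'\)-stable
subgroup of bounded index.
\end{proposition}

\begin{proof}
For the first claim, exchange \(G\) and \(D\) if necessary, so that
\(|\hat G\cap M|_r\geq r^{k/4}\). The orbits of \(\hat G\) on \(\Delta\) have size at most
\(b\ell\). So the exponent of \(\hat G\) divides \((b\ell)!\,|\Aut(S)|\), which is bounded by
Lemma~\ref{lem-orbits}. By Theorem~\ref{thm-rbp}, \(|\hat G|\) is bounded. Since
\(r^{k/4}\leq|\hat G|\), so are \(k\) and \(|M|\).

Now return to the original roles of \(G\) and \(D\). The subgroup \(\bar C\cap\bar K\) has
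index at most \(n!\,|M|\) in the normal subgroup \(\bar CM\) of \(\bar\Omega\). With
\(e=(n!\,|M|)!\), the group \(Z=(\bar CM)^{[e]}\) is therefore contained in
\(\bar C\cap\bar K\), and it is normal in \(\bar\Omega\). By Theorem~\ref{thm-rbp},
\([\bar C:Z]\leq\beta(nb,e)\). We conclude by Lemma~\ref{lem-stable}(b).
\end{proof}

\subsection{Descending a chief series}

\begin{proposition}\label{prop-bound}
There is a computable function \(f\) such that \(|G|\leq f(n)\) in every
\(n\)-factorization \(\Omega=GD\).
\end{proposition}

\begin{proof}
Let \(\Omega=\Lambda_0>\Lambda_1>\dots>\Lambda_s=1\) be a chief series. Both \(G\) and \(D\)
are \(\Lambda_0\)-stable. Propositions~\ref{prop-ab} and~\ref{prop-nonab}, applied to \(G\)
and to \(D\), give a computable function \(F\) with the following property: if \(G\) and
\(D\) have \(\Lambda_j\)-stable subgroups of index at most \(b\), they have
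\(\Lambda_{j+1}\)-stable subgroups of index at most \(F(n,b)\). We may assume
\(F(n,b)\geq b\).

The groups \((G\cap\Lambda_j)K\) decrease from \(G\) to \(K\), so they change at most \(n!\)
times. The same holds for the corresponding subgroups of \(D\). At a step where
neither changes, Lemma~\ref{lem-stable}(a) lets us keep the same stable subgroups.
So \(F\) is needed at most \(2\,n!\) times, whatever the length of the series. Let
\(f(n)\) be obtained by applying \(b\mapsto F(n,b)\) to \(1\), \(2\,n!\) times in a row. Then
\(G\) has a \(1\)-stable subgroup of index at most \(f(n)\), and this subgroup is trivial.
\end{proof}

\section{Decidability of finiteness and of irreducibility}\label{sec-dec}

\begin{theorem}\label{thm-dec}
There is an algorithm which, given any invertible-reversible Mealy automaton,
decides whether it generates a finite group. For two states, it also decides
whether the generated semigroup is free.
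\end{theorem}

\begin{proof}
Let \(n\) bound the numbers of states and letters. Count the distinct maps
\(\rho_{\mot u}\) with \(1\leq|\mot u|\leq f(n)+1\). If the group is infinite, so is the
semigroup; each length then contributes a new element, and the count exceeds
\(f(n)\). If the group is finite, the count is at most \(f(n)\) by
Theorem~\ref{th-main}. For the second claim, the semigroup of a reversible
two-state automaton is finite or free of rank~2~\cite[Section~4]{kli}.
\end{proof}

We turn to lattices. A \emph{BMW-group} is a group \(\Gamma\) acting on a product
\(\aut T_1\times\aut T_2\) of two infinite locally finite trees, preserving each
factor, and acting freely and transitively on the vertices~\cite{cap}. Fix a vertex
\((v_1,v_2)\). Let \(A\) and \(\Sigma\) be the sets of elements which move it to a
neighbour along \(\aut T_1\) and along \(\aut T_2\), respectively. Both sets are closed
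under inversion. For \(x\in A\) and \(i\in\Sigma\), there is a unique pair
\((i',x')\in\Sigma\times A\) with \(xi=i'x'\). The group is given by this finite table,
together with the inversion on \(A\) and \(\Sigma\). It is \emph{reducible} if it has a
subgroup of finite index which is the product of a group acting only on \(\aut T_1\) and
a group acting only on \(\aut T_2\). This holds if and only if the stabilizer of \(v_2\)
induces a finite group on \(\aut T_2\)~\cite[Proposition~1.2]{bumo}.

\begin{theorem}
It is decidable whether a BMW-group is reducible.
\end{theorem}

\begin{proof}
Following~\cite{gm}, define an automaton \(\aut A\) by \(\rho_x(i)=i'\) and
\(\delta_i(x)=x'\) whenever \(xi=i'x'\). The relations \(x^{-1}i'=ix'^{-1}\) and
\(x'i^{-1}=i'^{-1}x\) show that \(\aut A\) is invertible and reversible. The stabilizer of
\(v_2\) is generated by \(A\), and it acts on \(\Sigma^*\) through \(\pres{\aut A}\). The map
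\(\mot s\mapsto\mot s\cdot v_2\) from \(\Sigma^*\) onto the vertices of \(\aut T_2\) is
equivariant. So an element \(g\) acting trivially on \(\Sigma^*\) acts trivially on
\(\aut T_2\). Conversely, if \(g\) acts trivially on \(\aut T_2\), it fixes every letter \(i\),
and its section \(i^{-1}gi\) acts trivially on \(\aut T_2\) as well. By induction \(g\) fixes
all words. Hence the group induced on \(\aut T_2\) by the stabilizer of \(v_2\) is
\(\pres{\aut A}\), and Theorem~\ref{thm-dec} applies.
\end{proof}

We end with the two-letter criterion. An automaton is \emph{minimal} if distinct
states define distinct maps on words. It is \emph{\(\md\)-trivial} if, by repeatedly
minimizing it or its dual, one reaches the automaton with one state and one letter.
This condition implies finiteness~\cite{aklmp}. The converse is asserted
in~\cite[Section~5]{kli} for invertible-reversible automata with two states, or
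dually two letters. The following example comes from the smallest non-abelian case
of the configuration studied by Sims and Glauberman~\cite{sims,gla}.

\begin{proposition}\label{prop-example}
There is an invertible-reversible automaton with two letters and seven states which
generates the dihedral group of order~8 and is not \(\md\)-trivial.
\end{proposition}

\begin{proof}
Let \(H=\pres{a,b\mid a^2=b^2=(ab)^4=1}\), with central involution \(z=(ab)^2\). Let
\(\sigma\) be the transposition of \(\Sigma=\{0,1\}\). In the wreath product
\(H\wr\Sym(\Sigma)\), with the multiplication rule~\eqref{eq-sec}, consider the element
with permutation \(\sigma\) and sections \((b,b)\), and the element with permutation \(\id\)
and sections \((z,a)\). Both are involutions. The square of their product has
permutation \(\id\) and sections \((a,az)\), so it is an involution too. Sending \(a\) and \(b\)
to these two elements thus defines a homomorphism, hence an action of \(H\) on
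\(\Sigma^*\). On the non-trivial elements of \(H\), it is given by the following automaton.
\[
\begin{array}{c|ccccccc}
x & a & b & z & az & bz & ab & abz\\\hline
\rho_x & \sigma & \id & \id & \sigma & \id & \sigma & \sigma\\
\delta_0(x) & b & z & a & abz & az & bz & ab\\
\delta_1(x) & b & a & az & ab & z & abz & bz
\end{array}
\]
The last two rows are permutations of the states, so the automaton is
invertible-reversible. Every non-trivial normal subgroup of \(H\) contains \(z\), and
\(z(00)=01\), so the action is faithful. Hence the automaton is minimal and generates
\(H\). Its dual is minimal too, since \(\delta_0\neq\delta_1\). So neither of them is
\(\md\)-trivial.
\end{proof}

The step of~\cite{kli} which fails is the second lemma of Section~5. Applied to this
example, in which \(H\) is transitive on \(\Sigma^3\), it would say that two elements of
\(H\) which agree on one word of length~2 agree on all of them. But \(b\) fixes \(00\) and
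maps \(10\) to \(11\). The decidability statements of~\cite{kli} remain true, as special
cases of Theorem~\ref{thm-dec}. Our proof does not recover the running times stated
there.

\end{document}
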